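\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cC}{\mathcal{C}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{con}[thm]{Conjecture}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Free energy of the quantum Toda chain}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the free energy of the quantum Toda chain is given, at every temperature and pressure, by the Yang--Yang equation of the asymptotic Bethe ansatz. At zero temperature this proves Sutherland's 1978 formula for the ground state energy at every density. The key step is to place the chain in a uniform gravitational field, so that the pressure on the $j$th bond is proportional to $j$, as it is in the KPZ line ensemble. The partition function then becomes an explicit $N$-fold integral. As an application, we find the limit shape of the KPZ line ensemble when the line index is proportional to time.
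\end{abstract}

\section{Introduction}

In 1967 Toda \cite{Toda} proposed a chain of particles in which neighbours repel through an exponential potential. The quantum chain with $N$ particles has Hamiltonian
\begin{equation}\label{E:H}
H_N(p)=-\frac12\sum_{j=1}^N\partial_{x_j}^2+\sum_{j=1}^N\big(e^{-r_j}+p_jr_j\big),\qquad r_j=x_j-x_{j+1},\quad x_{N+1}=0 .
\end{equation}
Here $r_j$ is the stretch of the $j$th bond and $p_j>0$ is the pressure on it. We write $H_N(P)$ when every $p_j$ equals $P$. In that case the chain is anchored at one end and pushed with force $P$ at the other. Other values of the mass, the coupling and Planck's constant reduce to \eqref{E:H} by rescaling and translation. For an operator $H$ and an inverse temperature $\beta$, put
\[
F(\beta;H)=-\beta^{-1}\log\Tr e^{-\beta H},\qquad F(\infty;H)=\inf\operatorname{spec}H .
\]

The Toda chain is one of the basic integrable many-body systems. For fixed $N$, the spectrum of its periodic version is described by quantization conditions that go back to Gutzwiller, see \cite{Gut,PG,KL,An,NS,KT}. These conditions are implicit, and the predictions for $N\to\infty$ come from a different source. Sutherland \cite{Sut} applied the asymptotic Bethe ansatz and obtained a linear integral equation for the ground state energy. Combined with the entropy count of Yang and Yang \cite{YY}, the same ansatz predicts the free energy at all temperatures \cite{Th,Opp,HM}. This prediction is the input to the hydrodynamic theory of the chain \cite{SpBook}.

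We know of no proof of either prediction. Our main result, Theorem \ref{T:main}, establishes them. To state it, define
\[
K(\lambda)=\frac1\pi\operatorname{Re}\frac{\Gamma'(1+i\lambda)}{\Gamma(1+i\lambda)},\qquad G_\beta(v)=\frac1\beta\log(1+e^{\beta v}),\qquad G_\infty(v)=\max(v,0).
\]
The \textbf{Yang--Yang equation} asks for $\mu\in\R$ and $w\ge0$ with $\int(1+|\lambda|)w<\infty$ such that
\begin{equation}\label{E:YY}
w=G_\beta(E),\qquad E(\lambda)=\mu-\frac{\lambda^2}2+K*w(\lambda),\qquad \int_\R w=2\pi P .
\end{equation}

\begin{thm}\label{T:main}
For every $\beta\in(0,\infty]$ and $P>0$, equation \eqref{E:YY} has a unique solution. If $\mu(\beta,P)$ denotes its value of $\mu$, then
\[
\lim_{N\to\infty}\frac1NF\big(\beta;H_N(P)\big)=\mu(\beta,P).
\]
\end{thm}

Sutherland's formula concerns a ring of prescribed length. For $\ell\in\R$, let $H^{\rm per}_{N,\ell}=-\frac12\Delta+\sum_{j=1}^Ne^{-r_j}$ with $x_{N+1}=x_1-N\ell$, acting on $L^2$ of the hyperplane $\sum_jx_j=0$.

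\begin{thm}\label{T:ring}
For every $\beta\in(0,\infty]$ and $\ell\in\R$,
\begin{equation}\label{E:legendre}
\lim_{N\to\infty}\frac1NF\big(\beta;H^{\rm per}_{N,\ell}\big)=\sup_{P>0}\big(\mu(\beta,P)-P\ell\big).
\end{equation}
There is a unique pair $B>0$, $\rho\in L^2[-B,B]$ satisfying
\begin{equation}\label{E:suth}
\rho(\lambda)=\frac{\ell}{2\pi}+\int_{-B}^BK(\lambda-\lambda')\rho(\lambda')\,d\lambda'\quad\text{for }|\lambda|\le B,\qquad\int_{-B}^B\rho=1,
\end{equation}
and for $\beta=\infty$ the limit \eqref{E:legendre} equals $\frac12\int\lambda^2\rho(\lambda)\,d\lambda$.
\end{thm}

By the Feynman--Kac formula, the Toda chain describes Brownian paths with the same interaction as the KPZ$_t$ line ensemble $\{\cH^{(t)}_n\}$ of \cite{CH}. Dauvergne and Syed \cite{DS} located the line $\cH^{(t)}_n$ for $n$ much larger than $t$. They observed that the lines descend for $n\le t^{1-\epsilon}$ and have climbed back up by $n\ge t^{1+\epsilon}$. Theorem \ref{T:main} gives the exact profile in between.

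\begin{thm}\label{T:kpz}
If $t\to\infty$ and $n/t\to P\in(0,\infty)$, then in probability
\[
\frac{\cH^{(t)}_n(0)}t\longrightarrow-\frac1{24}-\mu(\infty,P).
\]
\end{thm}

\begin{remark}
We show in Section \ref{S:ring} that $\partial_P\mu(\infty,P)$ is the stretch $\ell$ in \eqref{E:suth}. The KPZ line ensemble therefore turns around at the pressure for which the quantum Toda ring has length zero.
\end{remark}

\subsection{Why should scattering data suffice? A discussion of Theorem \ref{T:main}}

Two Toda particles with momentum difference $\lambda$ scatter with phase $2\arg\Gamma(1+i\lambda)$, whose derivative is $2\pi K(\lambda)$. Suppose that $N$ particles on a ring were free apart from such pairwise collisions. Their momenta would then satisfy
\[
N\ell\lambda_j+\sum_k2\arg\Gamma(1+i\lambda_j-i\lambda_k)=2\pi n_j
\]
for distinct integers or half-integers $n_j$. Taking the $n_j$ consecutive leads to \eqref{E:suth}, and counting all choices leads to \eqref{E:YY}.

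For the Bose gas with contact interaction the corresponding equations are exact, and Dorlas, Lewis and Pul\'e \cite{DLP} deduced the Yang--Yang formula from them. Toda particles at positive density are never free, and the equations above fail at finite $N$ \cite{FF}. When $\ell<0$ the ring on which the particles are supposed to scatter even has negative length. Our proof makes no use of these equations, or of the eigenfunctions of the ring.

The closest earlier work concerns the classical chain. Spohn \cite{Sp} noticed that if the pressure grows linearly along the chain, then the Lax matrix is the tridiagonal model of Dumitriu and Edelman \cite{DE}. He recovered the free energy at constant pressure by differentiating in the height of the ramp. Guionnet and Memin \cite{GM} developed this into a large deviation principle. We use Spohn's differentiation step. The Lax matrix of the quantum chain has noncommuting entries, so we need a replacement for the matrix model.

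\subsection{Gravity, a linear pressure ramp, and a proof sketch}

We take our starting point from \cite{DS}, where a balance of forces gives the identity
\begin{equation}\label{E:DS}
\E\exp\big(\cH^{(t)}_{j+1}(0)-\cH^{(t)}_j(0)\big)=j/t .
\end{equation}
Its mechanical meaning is as follows. Once the parabola is removed, every line feels a downward force $1/t$, and the $j$th gap carries the weight of the $j$ lines above it. In the notation of \eqref{E:H},
\begin{equation}\label{E:parts}
\theta\sum_{j=1}^Nx_j=\sum_{j=1}^Nj\theta\,r_j .
\end{equation}
So a linear pressure ramp is the same thing as uniform gravity. The left side of \eqref{E:parts} involves only the centre of mass, and it acts on the eigenfunctions of the open chain by an imaginary shift of the momenta. This makes the ramp solvable.

\begin{thm}\label{T:exact}
Let $b_1,\dots,b_N$ be independent Brownian bridges from $0$ to $0$ on $[0,\beta]$. For every $\theta>0$,
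\[
\E\prod_{j=1}^{N-1}\Big(\int_0^\beta e^{b_{j+1}(s)-b_j(s)}ds\Big)^{-j\theta}=\frac{(2\pi\beta)^{N/2}}{\prod_{j=1}^N\Gamma(j\theta)}\,I_N(\theta),
\]
where, with $\lambda_{jk}=\lambda_j-\lambda_k$,
\[
I_N(\theta)=\frac1{(2\pi)^NN!}\int_{\R^N}e^{-\beta|\lambda|^2/2}\,\frac{\prod_{j,k}\Gamma(\theta+i\lambda_{jk})}{\prod_{j\ne k}\Gamma(i\lambda_{jk})}\,d\lambda .
\]
\end{thm}

We prove this in Section \ref{S:exact} from two known facts about Whittaker functions. We then set $\theta=q/N$ and analyze the two sides separately.

On the left, the pressure varies slowly along the chain. Section \ref{S:slow} shows that this side yields the integral of the unknown free energy over all pressures up to $q/\beta$. On the right, the poles of the Gamma functions form a Cauchy determinant, which describes free fermions. The remaining factor is a weak pair interaction with kernel $K$. This kernel is conditionally negative definite, so mean field theory is exact, and the mean field equation is \eqref{E:YY}. This is done in Section \ref{S:fermi}. The passage from a Cauchy determinant to a Fermi gas is borrowed from the physics literature \cite{MP}, and a similar mechanism produces dilogarithms in instanton counting \cite{NS,MY}.

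Section \ref{S:ring} treats the ring. In Section \ref{S:kpz} we return to the KPZ line ensemble, which by \eqref{E:DS} is locally a Toda chain at zero temperature and pressure $n/t$.

\subsection{Open problems}

Our results cover thermal states and ground states. The hydrodynamic theory also uses generalized Gibbs ensembles, built from the higher conserved quantities. The analysis of $I_N$ should adapt to these, but there is no longer a positive path integral on the other side.

\begin{con}
Let $V$ be a polynomial of even degree with positive leading coefficient. Replace the Hamiltonian by the conserved quantity with asymptotic eigenvalues $\sum_jV(\lambda_j)$. Then the free energy is given by \eqref{E:YY} with $V(\lambda)$ in place of $\lambda^2/2$.
\end{con}

It would also be interesting to replace the heat semigroup by powers of the Baxter operator. This leads to the lattice interface of Johnston and O'Connell \cite{JO}, whose surface tension governs many non-intersecting log-gamma polymers. At general slopes the potential in the corresponding integral is complex.

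\subsubsection*{Conventions}
The constants $c,C>0$ may differ between occurrences. They may depend on $\beta$ and on an upper bound for the pressures, but not on $N$ or $t$. A bar denotes a time average, and $\|\cdot\|$ is the supremum norm. For a signed measure $\sigma$ we put $K[\sigma]=\iint K(\lambda-\lambda')\,d\sigma(\lambda)\,d\sigma(\lambda')$, and we identify densities with measures.

\section{Preliminaries}

\subsection{Brownian loops}

Fix $\beta<\infty$. Let $b_j$ be independent bridges as in Theorem \ref{T:exact}, and put $\omega_j=b_j-\bar b_j$. For loops $\omega,\omega'$ of mean zero, define
\[
a(\omega,\omega')=\frac1\beta\int_0^\beta e^{\omega'(s)-\omega(s)}ds,\qquad\text{so that}\qquad 0\le\log a(\omega,\omega')\le\|\omega\|+\|\omega'\| .
\]
The lower bound is Jensen's inequality. We will repeatedly use
\begin{equation}\label{E:gamma}
\int_\R\exp(-qr-Ae^{-r})\,dr=\Gamma(q)A^{-q},\qquad q,A>0 .
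\end{equation}

\begin{lemma}\label{L:loops}
With $q_j=\beta p_j$ and $\omega_{N+1}=0$,
\[
\Tr e^{-\beta H_N(p)}=(2\pi\beta)^{-N/2}\prod_{j=1}^N\Gamma(q_j)\beta^{-q_j}\cdot\E\prod_{j=1}^Na(\omega_j,\omega_{j+1})^{-q_j}.
\]
\end{lemma}

\begin{proof}
The Feynman--Kac formula writes the trace as $(2\pi\beta)^{-N/2}$ times an integral over the loops $x_j+b_j(s)$. Change variables from $x$ to the time-averaged stretches $\bar r_j$. The Jacobian is one, and the weight becomes $\prod_j\exp(-q_j\bar r_j-\beta a(\omega_j,\omega_{j+1})e^{-\bar r_j})$. Now apply \eqref{E:gamma}.
\end{proof}

The same computation shows that $\int_0^\beta e^{-r_j(s)}ds$ has the Gamma law with shape $\beta p_j$. Thus $e^{-r_j}$ has mean $p_j$, which is the counterpart of \eqref{E:DS}.

Finally, if $\Tr e^{-\beta H}<\infty$ for all $\beta$, then $F(\beta;H)$ is nondecreasing in $\beta$. Since $\Tr e^{-\beta H}\le e^{-(\beta-1)F(\infty;H)}\Tr e^{-H}$, we have
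\begin{equation}\label{E:sandwich}
F(\beta;H)\le F(\infty;H)\le\frac{\beta F(\beta;H)-F(1;H)}{\beta-1},\qquad\beta>1 .
\end{equation}

\subsection{The Yang--Yang equation}

The standard formulas for the digamma function give
\[
\pi\big(K(\lambda)-K(0)\big)=\int_0^\infty\frac{1-\cos\lambda k}{e^k-1}\,dk=\sum_{n\ge1}\frac{\lambda^2}{n(n^2+\lambda^2)} .
\]
Hence $K$ is even, increases on $[0,\infty)$, and tends to infinity logarithmically. All its derivatives of positive order are bounded and vanish at infinity. If $\sigma$ has total mass zero and a finite first moment, then
\begin{equation}\label{E:negative}
K[\sigma]=-\frac1\pi\int_0^\infty\frac{|\hat\sigma(k)|^2}{e^k-1}\,dk\le0 .
\end{equation}
Let $\cC(\lambda)=1/(\pi(1+\lambda^2))$ be the Cauchy density. Convolution with $\cC$ multiplies $\cos\lambda k$ by $e^{-k}$, so
\begin{equation}\label{E:cauchy}
\cC*K=K+\cC .
\end{equation}

\begin{lemma}\label{L:YY}
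Equation \eqref{E:YY} has a unique solution for every $(\beta,P)\in(0,\infty]\times(0,\infty)$. The number $\mu$ and the function $E$ depend continuously on $(\beta,P)$, the latter locally uniformly. The function $E$ is even and concave, and $w$ has Gaussian tails.
\end{lemma}

\begin{proof}
Let $\mathcal U$ be the set of functions that vanish at $0$ and have Lipschitz constant at most $2\pi P\|K'\|$. It is convex, and compact under locally uniform convergence. For $U\in\mathcal U$ there is a unique $z$ such that $w_U=G_\beta(z-\lambda^2/2+U)$ has integral $2\pi P$. As long as $(\beta,P)$ stays in a compact set, $z$ is bounded and $w_U$ has uniform Gaussian tails. It follows that $U\mapsto K*w_U-K*w_U(0)$ is a continuous map of $\mathcal U$ into itself. The Schauder--Tychonoff theorem gives a fixed point, which solves \eqref{E:YY}.

For two solutions, since $G_\beta$ is nondecreasing and $1$-Lipschitz,
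\[
\int(w-\tilde w)^2\le\int(E-\tilde E)(w-\tilde w)=K[w-\tilde w]\le0 .
\]
So $w=\tilde w$, and then $\mu=\tilde\mu$. Uniqueness gives evenness, and together with the compactness above it gives continuity.

For concavity we may therefore assume $\beta<\infty$. Put $u=K*w$. By \eqref{E:cauchy}, $u=\cC*(u-w)$. Differentiating twice and using the convexity of $G_\beta$,
\[
E''=\cC*(E-w)''\le\cC*\big[(1-G_\beta'(E))E''\big].
\]
Now $E''\to-1$ at infinity and $0<G_\beta'<1$. A positive maximum of $E''$ would contradict this inequality.
\end{proof}

\subsection{Key inputs}

\subsubsection{Whittaker functions}

Let $H^\circ_N=-\frac12\Delta+\sum_{j=1}^{N-1}e^{x_{j+1}-x_j}$ be the open chain on $\R^N$. Its eigenfunctions are the Whittaker functions
\[
\Psi_\lambda(x)=\int\exp\Big(i\sum_{k=1}^N\lambda_k(S_k-S_{k-1})-\sum_{1\le j\le k<N}\big(e^{T_{k,j}-T_{k+1,j}}+e^{T_{k+1,j+1}-T_{k,j}}\big)\Big)\prod_{1\le j\le k<N}dT_{k,j},
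\]
where $T_{N,j}=x_j$, $S_k=\sum_{j\le k}T_{k,j}$ and $S_0=0$. They satisfy $H_N^\circ\Psi_\lambda=\frac12|\lambda|^2\Psi_\lambda$. See \cite{OC} for background. Put
\[
s_N(\lambda)=\frac1{(2\pi)^NN!}\prod_{j\ne k}\frac1{\Gamma(i\lambda_{jk})}\ge0,\qquad\lambda\in\R^N .
\]

\begin{lemma}[Plancherel theorem, \cite{STS,Koz}]\label{L:planch}
The map $f\mapsto\int f(x)\overline{\Psi_\lambda(x)}\,dx$ extends from $C_c^\infty(\R^N)$ to an isometry of $L^2(\R^N)$ into $L^2(\R^N,s_N(\lambda)d\lambda)$.
\end{lemma}

\begin{lemma}[Stade's identity, \cite{Sta,OSZ}]\label{L:stade}
For $\lambda\in\R^N$ and $\theta>0$,
\[
\int_{\R^N}|\Psi_\lambda(x)|^2\exp\Big(-e^{-x_N}-\theta\sum_jx_j\Big)dx=\prod_{j,k=1}^N\Gamma(\theta+i\lambda_{jk}).
\]
\end{lemma}

This is the usual identity for a product of two Whittaker functions, taken at the spectral parameters $\theta/2\pm i\lambda_j$.

\subsubsection{The KPZ line ensemble}\label{S:kpzinputs}

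The following facts are needed only for Theorem \ref{T:kpz}. We use the normalization of \cite{DS}, and write $X_j(s)=\cH^{(t)}_j(s)+s^2/(2t)$.
\begin{enumerate}
\item[(a)] The process $(X_j)$ is stationary. Given the ensemble outside $\{1,\dots,m\}\times(0,L)$, the top $m$ lines of $\cH^{(t)}$ on $[0,L]$ are standard Brownian bridges reweighted by $\exp(-\sum_{j\le m}\int_0^Le^{\cH_{j+1}-\cH_j})$. See \cite{CH,Nica}.
\item[(b)] Identity \eqref{E:DS} holds for all $j$ and $t$ \cite[Theorem 1.5]{DS}.
\item[(c)] For $\epsilon>0$ there are $c,C>0$ such that for all $t\ge1$, $j\ge1$ and $y\ge C(tj^{2\epsilon}+t^{1/4}j^{3/4+2\epsilon})$,
\[
\prob\big(|X_j(0)-\log(t^{1-j}(j-1)!)|>y+t\big)\le2e^{-cy}.
\]
This is a weak form of \cite[Theorem 1.1]{DS}.
\item[(d)] There is a universal $c>0$ such that for all $j,t,L,y$, with probability at least $1-2e^{-cy^2}$,
\[
|X_j(s)-X_j(s')|\le y\sqrt{|s-s'|\log(2L/|s-s'|)}\qquad\text{for all distinct }s,s'\in[0,L].
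\]
This is due to Wu \cite{Wu}, see \cite[Section 2.3]{DS}.
\item[(e)] As $t\to\infty$, $X_1(0)/t\to-1/24$ in probability \cite{ACQ}.
\end{enumerate}

\section{The partition function under gravity}\label{S:exact}

\begin{proof}[Proof of Theorem \ref{T:exact}]
Let $M$ be multiplication by the square root of $\exp(-e^{-x_N}-\theta\sum_jx_j)$. We compute the Hilbert--Schmidt norm of the integral operator $e^{-\beta H_N^\circ/2}M$ in two ways.

The operator $H_N^\circ$ is essentially self-adjoint on $C_c^\infty$. So the isometry of Lemma \ref{L:planch} carries $e^{-\beta H_N^\circ/2}$ to multiplication by $e^{-\beta|\lambda|^2/4}$. After composing with this isometry, our operator has kernel $e^{-\beta|\lambda|^2/4}\overline{\Psi_\lambda(x)}M(x)$. By Tonelli's theorem and Lemma \ref{L:stade}, its squared norm is $I_N(\theta)$.

By the semigroup property, the squared norm is also $\int e^{-\beta H_N^\circ}(x,x)M(x)^2dx$. Put $A_j=\int_0^\beta e^{b_{j+1}-b_j}ds$ for $j<N$, and $A_N=1$. By the Feynman--Kac formula and \eqref{E:parts}, this integral equals
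\[
(2\pi\beta)^{-N/2}\,\E\int_{\R^N}\prod_{j=1}^N\exp\big(-j\theta r_j-A_je^{-r_j}\big)\,dr .
\]
Formula \eqref{E:gamma} completes the proof.
\end{proof}

\section{Chains with slowly varying pressure}\label{S:slow}

Fix $\beta<\infty$. We show that when the pressure varies slowly, the free energy is the integral of a local one. In this section $\phi:[0,\infty)\to[0,\infty)$ is continuous, $t\to\infty$, and $N/t\to P\in(0,\infty)$.

\begin{lemma}\label{L:slow}
There is a Lipschitz function $\kappa$ on $[0,\infty)$, depending only on $\beta$, such that
\[
\frac1t\log\E\prod_{j=1}^Na(\omega_j,\omega_{j+1})^{-\phi(j/t)}\longrightarrow\int_0^P\kappa(\phi(u))\,du .
\]
This holds whether $\omega_{N+1}=0$, or $\omega_{N+1}=\omega_1$, or the last factor is omitted.
\end{lemma}

\begin{proof}
Let $y_m(q)=\log\E\prod_{j<m}a(\omega_j,\omega_{j+1})^{-q}$. This function is convex and nonincreasing, and $-Cmq\le y_m(q)\le0$ by Jensen's inequality. So $y_m/m$ is Lipschitz, uniformly in $m$. Every factor is at most one, and deleting a factor shows that $y_{m+m'}\le y_m+y_{m'}$. Hence $y_m/m$ converges, locally uniformly, to a Lipschitz function $\kappa$.

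Fix $m$ and cut the $N$ loops into consecutive blocks of size $m$, with one shorter block if needed. Delete the last factor and all factors that join different blocks. This increases the expectation and makes it a product over blocks. The exponents within a block differ by $o(1)$. By monotonicity in the exponents, $t^{-1}$ times the logarithm of the new expectation tends to $\int_0^Pm^{-1}y_m(\phi(u))\,du$.

To bound the effect of the deletion, tilt the law of each block by its remaining factors. The tilted law of a block has density at most $e^{Cm}$. Since $\E e^{c\|\omega_1\|^2}<\infty$ for some $c>0$, Jensen's inequality shows that each $\|\omega_j\|$ has tilted mean at most $C\sqrt m$. By Jensen's inequality again, restoring the deleted factors lowers the logarithm by at most $C\sqrt m\,(N/m+1)$. Let $t\to\infty$ and then $m\to\infty$.
\end{proof}

Define the continuous function
\[
g(q)=\tfrac12\log(2\pi\beta)-\log\Gamma(q)+q\log\beta-\kappa(q),\qquad q>0 .
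\]
It is $\log q+O(1)$ near $0$.

\begin{cor}\label{C:slow}
\begin{enumerate}
\item[(i)] Suppose $\phi(u)\ge c\min(u,1)$, and let $p_j=\phi(j/t)$. Then
\[
\frac\beta tF(\beta;H_N(p))\longrightarrow\int_0^Pg(\beta\phi(u))\,du .
\]
In particular $\beta F(\beta;H_N(P))/N\to g(\beta P)$.
\item[(ii)] Fix $q>0$ and let $\theta=q/N$. Then $\theta\log I_N(\theta)\to\Phi(q):=-\int_0^qg(u)\,du$.
\end{enumerate}
\end{cor}

\begin{proof}
Part (i) follows from Lemmas \ref{L:loops} and \ref{L:slow}. The Riemann sums of $\log\Gamma(\beta\phi(u))$ converge because this function is $O(1+|\log u|)$ on bounded intervals.

For (ii), the product in Theorem \ref{T:exact} equals $Ye^\xi\prod_{j<N}\beta^{-j\theta}$, where
\[
Y=\prod_{j<N}a(\omega_j,\omega_{j+1})^{-j\theta},\qquad\xi=\theta\sum_{j=1}^N(\bar b_j-\bar b_N).
\]
The variable $\xi$ is a centered Gaussian with bounded variance. Also $Y\le1$ and $\E Y\ge e^{-CN}$. The event $|\xi|>N^{2/3}$ contributes at most $Ce^{-cN^{4/3}}$ to both $\E Y$ and $\E Ye^\xi$, so $\log\E Ye^\xi=\log\E Y+O(N^{2/3})$. Now apply Theorem \ref{T:exact}, and Lemma \ref{L:slow} with $t=1/\theta$ and $\phi(u)=u$.
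\end{proof}

\section{Computing the free energy}\label{S:fermi}

In this section we identify $g$ and prove Theorem \ref{T:main}. Fix $\beta<\infty$ and $q>0$, and let $\theta=q/N$. Cauchy's determinant formula and the relation $\Gamma(1+z)=z\Gamma(z)$ give
\[
\frac{\prod_{j,k}\Gamma(\theta+i\lambda_{jk})}{\prod_{j\ne k}\Gamma(i\lambda_{jk})}=D(\lambda)\prod_{j,k}\frac{\Gamma(1+\theta+i\lambda_{jk})}{\Gamma(1+i\lambda_{jk})},\qquad D(\lambda)=\det\Big[\frac1{\theta+i\lambda_{jk}}\Big]\ge0 .
\]
The second derivative of $\log\Gamma$ is bounded on $\operatorname{Re}z\ge1$. So with $\Lambda=\theta\sum_j\delta_{\lambda_j}$,
\begin{equation}\label{E:meanfield}
\prod_{j,k}\frac{\Gamma(1+\theta+i\lambda_{jk})}{\Gamma(1+i\lambda_{jk})}=\exp\Big(\frac\pi\theta K[\Lambda]+O(1)\Big),
\end{equation}
uniformly in $\lambda$ and $N$.

We first study the gas without this interaction. Call a smooth function $U$ \emph{admissible} if all its derivatives of positive order are bounded. Put
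\[
Z_N(U)=\frac1{(2\pi)^NN!}\int_{\R^N}D(\lambda)\prod_je^{U(\lambda_j)-\beta\lambda_j^2/2}\,d\lambda,\qquad J(U)=\frac1{2\pi}\int_\R\int_{-\infty}^{U(\lambda)-\beta\lambda^2/2}\log(1+e^v)\,dv\,d\lambda .
\]

\begin{lemma}\label{L:free}
For admissible $U$, we have $\theta\log Z_N(U)\to\min_{z\in\R}\big(J(U+z)-qz\big)$. The minimizer $z_*$ is the unique $z$ for which the measure
\[
\nu_{U,z}=\frac1{2\pi}\log\big(1+e^{z+U(\lambda)-\beta\lambda^2/2}\big)\,d\lambda
\]
has mass $q$.
\end{lemma}

\begin{proof}
The function $h=e^{U-\beta\lambda^2/2}$ is a Schwartz function. Let $R$ be the operator with kernel
\[
\frac{\sqrt{h(\lambda)h(\lambda')}}{2\pi(\theta+i(\lambda-\lambda'))}=\frac{\sqrt{h(\lambda)h(\lambda')}}{2\pi}\int_0^\infty e^{-\theta x-i(\lambda-\lambda')x}dx .
\]
It is positive and trace class, with norm at most $\|h\|$. By the Fredholm expansion, $Z_N(U)$ is the coefficient of $e^{Nz}$ in $\det(1+e^zR)$.

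Let $\check h(x)=\frac1{2\pi}\int h(\lambda)e^{i\lambda x}d\lambda$. For $m\ge1$, with $x_{m+1}=x_1$,
\[
\Tr R^m=\int_{(0,\infty)^m}\prod_{j=1}^me^{-\theta x_j}\,\check h(x_j-x_{j+1})\,dx .
\]
Substitute $x_1=s/\theta$ and $x_j=x_1+u_j$ for $j\ge2$. Since $\check h$ is bounded and integrable, dominated convergence gives $\theta\Tr R^m\to\frac1{2\pi m}\int h^m$. By polynomial approximation,
\[
\theta\Tr f(R)\longrightarrow\frac1{2\pi}\int_\R\int_0^\infty f\big(h(\lambda)e^{-s}\big)\,ds\,d\lambda
\]
whenever $f(r)/r$ is continuous on $[0,\|h\|]$. In particular $\theta\log\det(1+e^zR)\to J(U+z)$. The convergence is locally uniform in $z$, by monotonicity.

Let $S$ be a sum of independent Bernoulli variables with parameters $e^zr/(1+e^zr)$, where $r$ runs over the eigenvalues of $R$. Then
\[
e^{Nz}Z_N(U)=\det(1+e^zR)\,\prob(S=N),
\]
and $\theta\,\E S$ converges to the mass of $\nu_{U,z}$. This mass equals $\partial_zJ(U+z)$, and it increases strictly from $0$ to $\infty$. We can therefore choose $z=z_N\to z_*$ so that $\E S=N$. A sum of independent Bernoulli variables with integer mean has a mode at its mean \cite{Dar}, and this extends to infinite sums by truncation. Since $\operatorname{Var}S\le N$, Chebyshev's inequality gives $\prob(S=N)\ge c/\sqrt N$. The lemma follows.
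\end{proof}

For a finite positive measure $\nu$ with finite first moment, the function $U_\nu=2\pi K*\nu$ is admissible. Define
\[
\mathcal G(\nu,z)=J(U_\nu+z)-z\,\nu(\R)-\pi K[\nu].
\]

\begin{lemma}\label{L:mf}
We have $\Phi(q)\le\mathcal G(\nu,z)$ for every such $\nu$ of mass $q$ and every $z\in\R$. Equality holds for $\nu=\beta w(\lambda)\,d\lambda/2\pi$ and $z=\beta\mu$, where $(\mu,w)$ solves \eqref{E:YY} with $P=q/\beta$.
\end{lemma}

\begin{proof}
Expanding $K[\Lambda]$ around $\nu$ in \eqref{E:meanfield} gives
\begin{equation}\label{E:linearize}
I_N(\theta)=e^{O(1)}\,Z_N(U_\nu)\,e^{-\pi K[\nu]/\theta}\;\E_\nu\exp\Big(\frac\pi\theta K[\Lambda-\nu]\Big).
\end{equation}
Here $\E_\nu$ refers to the probability density proportional to the integrand of $Z_N(U_\nu)$. The measures $\Lambda$ and $\nu$ have the same mass, so the expectation is at most one by \eqref{E:negative}. Lemma \ref{L:free} and Corollary \ref{C:slow}(ii) give the inequality.

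Now take $\nu$ and $z$ from \eqref{E:YY}. That equation says exactly that $\nu=\nu_{U_\nu,z}$ and that this measure has mass $q$. So $z$ is the minimizer in Lemma \ref{L:free}. For admissible $f$ and small real $s$, the same lemma gives
\[
\limsup_{N\to\infty}\theta\log\E_\nu\exp\Big(\frac s\theta\int f\,d\Lambda\Big)\le J(U_\nu+z+sf)-J(U_\nu+z)=s\int f\,d\nu+O(s^2).
\]
By Chernoff's bound, $\int f\,d\Lambda\to\int f\,d\nu$ in probability. Taking $f\in C_c^\infty$ and $f=\sqrt{1+\lambda^2}$, we see that the Wasserstein distance $W_1(\L, \n)$ between $\Lambda$ and $\nu$, which we denote by $W$, tends to $0$ in probability. Since $K*(\Lambda-\nu)$ has Lipschitz constant at most $2q\|K'\|$, we have $|K[\Lambda-\nu]|\le2q\|K'\|W$. The expectation in \eqref{E:linearize} is therefore $e^{o(N)}$, which gives equality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Let $\beta<\infty$ and $q=\beta P$, and take $\nu,z$ as in the equality case of Lemma \ref{L:mf}. For small $\eta$ of either sign,
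\[
\Phi((1+\eta)q)\le\mathcal G((1+\eta)\nu,z),
\]
with equality at $\eta=0$. Both sides are differentiable in $\eta$, so their derivatives at $0$ agree:
\[
-q\,g(q)=\int U_\nu\,d\nu-zq-2\pi K[\nu]=-zq .
\]
Hence
\begin{equation}\label{E:gmu}
g(\beta P)=\beta\mu(\beta,P),
\end{equation}
and Corollary \ref{C:slow}(i) proves the theorem for $\beta<\infty$. For $\beta=\infty$, divide \eqref{E:sandwich} by $N$, let $N\to\infty$, and then let $\beta\to\infty$ using the continuity in Lemma \ref{L:YY}.
\end{proof}

The theorem shows that $\mu(\beta,P)$ increases to $\mu(\infty,P)$ as $\beta\to\infty$. So the last step also applies to varying pressures, by monotone convergence. In the setting of Corollary \ref{C:slow}(i),
\begin{equation}\label{E:ground-profile}
\frac1tF(\infty;H_N(p))\longrightarrow\int_0^P\mu(\infty,\phi(u))\,du .
\end{equation}

\section{The ring and Sutherland's equation}\label{S:ring}

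\begin{proof}[Proof of \eqref{E:legendre}]
Let $\beta<\infty$, and let $Z^{\rm per}_N(L)=\Tr e^{-\beta H^{\rm per}_{N,L/N}}$. This is $(2\pi\beta/N)^{1/2}$ times the integral, over $\{x_N=0\}$, of the diagonal heat kernel of the same operator on $\R^N$. The Feynman--Kac weight is nondecreasing in $L$, and it is jointly log-concave in $L$, $x$ and the bridges. So $Z_N^{\rm per}$ is nondecreasing, and it is log-concave by Pr\'ekopa's theorem.

Integrating over $L$ makes the $N$ stretches free variables. As in Lemma \ref{L:loops}, with $\omega_{N+1}=\omega_1$,
\[
\int_\R e^{-qL}Z_N^{\rm per}(L)\,dL=\Big(\frac{2\pi\beta}N\Big)^{1/2}\Big(\frac{\Gamma(q)\beta^{-q}}{\sqrt{2\pi\beta}}\Big)^N\E\prod_{j=1}^Na(\omega_j,\omega_{j+1})^{-q}=e^{-Ng(q)+o(N)}
\]
for all $q>0$, by Lemma \ref{L:slow}.

Put $f_N(\ell)=N^{-1}\log Z_N^{\rm per}(N\ell)$. Monotonicity gives $f_N(\ell)\le q\ell-g(q)+o(1)$ for each $q$, uniformly in $\ell$. Also $f_N(\ell)$ is bounded below for each $\ell$. To see this, bound $Z_N^{\rm per}(N\ell)$ below by its average over $[N\ell-N,N\ell]$, restrict every $\bar r_j$ to $[\ell-1,\ell]$, and apply Jensen's inequality to the loops.

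Thus every subsequence of $(f_N)$ has a further subsequence converging locally uniformly to a finite, concave, nondecreasing function $f$. Laplace's method gives $\sup_\ell(f(\ell)-q\ell)=-g(q)$, the tails being controlled by the upper bound at $q/2$ and $2q$. By concave duality $f(\ell)=\inf_{q>0}(q\ell-g(q))$. With \eqref{E:gmu}, this is \eqref{E:legendre} for $\beta<\infty$.

For $\beta=\infty$, apply \eqref{E:sandwich} and exchange the suprema over $\beta$ and $P$.
\end{proof}

From now on $\beta=\infty$, and we write $\mu(P)=\mu(\infty,P)$. By Lemma \ref{L:YY}, the set $\{E>0\}$ is an interval $(-B(P),B(P))$, and $B(P)$ is continuous in $P$.

\begin{lemma}\label{L:B}
As $P\to\infty$ we have $B(P)\to\infty$. As $P\to0$ we have $B(P)\to0$ and $\mu(P)\to0$.
\end{lemma}

\begin{proof}
The function $w$ is even and nonincreasing on $[0,\infty)$. So for $\lambda\ge0$,
\[
(K*w)'(\lambda)=\int_0^\infty K'(v)\big(w(\lambda-v)-w(\lambda+v)\big)\,dv\in[0,2\pi P\|K'\|].
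\]
Since $E(B)=0$, we get $w(\lambda)\le(B^2-\lambda^2)/2$ on $[-B,B]$, and hence $P\le B^3/(3\pi)$. We also get $w(0)\ge B^2/2-2\pi\|K'\|PB$, while concavity gives $2\pi P\ge Bw(0)$. Together these force $B\to0$ as $P\to0$. Finally, $\mu=B^2/2-K*w(B)$.
\end{proof}

\begin{lemma}\label{L:suth}
For each $B>0$ there is a unique pair $(\ell_B,\rho_B)$ solving \eqref{E:suth}. The map $B\mapsto\ell_B$ is a decreasing bijection from $(0,\infty)$ to $\R$. For all $P,B>0$,
\begin{equation}\label{E:super}
\mu(P)-P\ell_B\le\frac12\int\lambda^2\rho_B(\lambda)\,d\lambda,
\end{equation}
with equality if $B=B(P)$.
\end{lemma}

\begin{proof}
By \eqref{E:negative}, the functional $2\pi(\int\rho^2-K[\rho])$ is strictly convex and coercive on the set of $\rho\in L^2[-B,B]$ with $\int\rho=1$. Equation \eqref{E:suth} is its Euler--Lagrange equation. This gives existence and uniqueness, and shows that $\ell_B$ is the minimum value.

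Extend $\rho=\rho_B$ by zero and put $Q=\rho-K*\rho$. By \eqref{E:cauchy}, $\cC*Q=-K*\rho$, so $Q-\cC*Q=\rho$. On $[-B,B]$ we have $Q=\ell_B/2\pi$. Outside, $Q$ agrees with the continuous function $\cC*Q$, which tends to $-\infty$ and is everywhere strictly less than $\sup Q$. It follows that
\[
Q\le\ell_B/2\pi\ \text{ on }\R,\qquad\text{and hence}\qquad\rho=Q-\cC*Q>0\ \text{ on }[-B,B].
\]

By this positivity, the minimizer for one value of $B$ is not the minimizer for a larger value. So $\ell_B$ is strictly decreasing. Rescaling the minimization to probability densities on $[-1,1]$ shows that $\ell_B$ is continuous. The bound $\ell_B\ge\pi/B-2\pi K(2B)$ gives $\ell_B\to\infty$ as $B\to0$. Testing with the uniform density gives $\ell_B\to-\infty$ as $B\to\infty$.

Finally, let $(\mu,w)$ solve \eqref{E:YY} at pressure $P$. The inequality $E\le w$ reads $\mu-\lambda^2/2\le w-K*w$. Integrating it against $\rho$,
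\[
\mu-\frac12\int\lambda^2\rho\le\int wQ\le P\ell_B .
\]
If $B=B(P)$, both inequalities are equalities.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{T:ring}]
Given $\ell$, Lemma \ref{L:suth} provides a unique $B$ with $\ell_B=\ell$. By Lemma \ref{L:B} and continuity, $B=B(P)$ for some $P$. So \eqref{E:super} evaluates the supremum in \eqref{E:legendre}.
\end{proof}

Inequality \eqref{E:super} also says that $\ell_{B(P)}$ is a supergradient of $\mu$ at $P$. Since $\ell_{B(P)}$ is continuous in $P$, the function $\mu$ is concave and continuously differentiable, with $\mu'(P)=\ell_{B(P)}$.

\section{The profile of the KPZ line ensemble}\label{S:kpz}

We now prove Theorem \ref{T:kpz}. Throughout, $t$ is large, $n/t\to P$, and
\[
r_j=X_j-X_{j+1},\qquad L=t^{7/4},\qquad d=t^{0.9}.
\]
Bars denote averages over $[0,L]$. The plan is to read off the $\bar r_j$ from the response of a partition function to small changes in the pressures.

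For $m\le n$, let $\mathcal F_m$ be generated by the ensemble outside $\{1,\dots,m\}\times(0,L)$. Let $\mathsf W$ be the measure of $m$ Brownian bridges from $(X_j(0))_{j\le m}$ to $(X_j(L))_{j\le m}$, with total mass equal to the Gaussian transition density. Define
\[
\cZ_m(p)=\int\exp\Big(-\int_0^L\sum_{j=1}^m\big(e^{-r_j}+p_jr_j\big)ds\Big)d\mathsf W,
\]
where $r_m$ is measured from the given curve $X_{m+1}$.

By the Cameron--Martin theorem, adding the parabola tilts each bridge by $\exp(-t^{-1}\int_0^LX_j)$. So by fact (a) of Section \ref{S:kpzinputs} and \eqref{E:parts}, the conditional law of the top $m$ lines is proportional to the integrand above with $p^0_j=j/t$. Therefore
\begin{equation}\label{E:laplace}
\E\Big[\exp\Big(-L\sum_{j\le m}(p_j-p_j^0)\bar r_j\Big)\,\Big|\,\mathcal F_m\Big]=\frac{\cZ_m(p)}{\cZ_m(p^0)} .
\end{equation}

Let $\mathcal A_m\in\mathcal F_m$ be the event that
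\begin{gather*}
|X_{m+1}(s)-X_{m+1}(s')|\le\min\big(1+t^{0.1}|s-s'|,\,d\big)\qquad\text{for all }s,s'\in[0,L],\\
\sum_{j\le m}e^{-r_j(s)}\le mt^{0.01}\quad\text{and}\quad X_1(s)-X_{m+1}(s)\le t^{1.01}\qquad\text{for }s\in\{0,L\}.
\end{gather*}
The three conditions follow with high probability from (d) with $y=\log t$, from (b) and Markov's inequality, and from (c). They give $\prob(\mathcal A_m^c)\le Ct^{-0.01}$ for all $m\le n$.

\begin{lemma}\label{L:window}
Suppose $m\le n$ and $j/(2t)\le p_j\le2j/t$ for all $j\le m$. Put $F_m(p)=F(\infty;H_m(p))$. Then $F_m(p)\le Cm(m/t)^{2/3}$, and on $\mathcal A_m$,
\[
\big|\log\cZ_m(p)+LF_m(p)\big|\le CLmt^{-0.1}.
\]
\end{lemma}

\begin{proof}
For the first claim, put $R=(t/m)^{1/3}$. Use as a trial function a product of bumps of width $R$ centered at $x_j=3R(m+1-j)$. Each particle contributes at most $CR^{-2}$ to the energy.

Write $H=H_m(p)$ and $F=F_m(p)$, and let $V^+(x)=\sum_j(e^{-r_j}+p_j|r_j|)$. The potential of $H$ is at least $V^+/2-Cm$. Hence $|F|\le Cm$, and the heat kernel satisfies $\|e^{-H}(x,\cdot)\|_2\le C^m$. Let $\Omega>0$ be the normalized ground state. Then $\|\Omega\|\le C^m$ and $\int V^+\Omega^2\le Cm$. For large $C_1$, the set $S=\{V^+\le C_1m\}$ therefore has $\int_S\Omega^2\ge1/2$, and so $\int_S\Omega\ge C^{-m}$.

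\emph{Upper bound.} Replace $X_{m+1}$ by the constant $X_{m+1}(0)-d$, which lies below it. This lowers $e^{-r_m}$ and raises $p_mr_m$ by at most $2dp_m\le4mt^{-0.1}$. What remains is a value of the kernel of $e^{-LH}$, which is at most $C^me^{-(L-2)F}$.

\emph{Lower bound.} Let $\tau=t^{3/2}$ and $h=X_{m+1}(0)+2d$. Restrict to paths whose positions relative to $h$ lie in $S$ at the times $\tau$ and $L-\tau$. On $[\tau,L-\tau]$ replace $X_{m+1}$ by $h$. This raises $e^{-r_m}$ and lowers $p_mr_m$ by at most $3dp_m$. The middle interval thus contributes at least
\[
e^{-3dp_mL}\,\big\langle\mathbf 1_S,e^{-(L-2\tau)H}\mathbf 1_S\big\rangle\ge e^{-3dp_mL}\,e^{-(L-2\tau)F}\,C^{-2m}.
\]
It remains to show that each end interval contributes at least $\exp(-Cmt^{1.51})$, uniformly over the endpoint $x'\in S$.

Consider $[0,\tau]$, and let $x_j=X_j(0)-X_{m+1}(0)$. On $\mathcal A_m$,
\[
\sum_j|r_j(0)|\le x_1+2\sum_je^{-r_j(0)}\le Ct^{1.01}.
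\]
So $V^+(x)\le Cmt^{0.01}$ and $|x|^2\le Cmt^{2.02}$. For $x'\in S$ we have $|x'_j|\le2C_1mt/j$, so $|x'|^2\le Cmt^3$. Force each bridge to stay within distance $1$ of
\[
\gamma_j(s)=X_{m+1}(0)+\Big(1-\frac s\tau\Big)x_j+\frac s\tau x_j'+\min\big(t^{0.1}s,\ h-X_{m+1}(0)\big).
\]
We have $\int_0^\tau|\dot\gamma|^2\le Cmt^{3/2}$. By the Cameron--Martin theorem and the standard estimate for a bridge staying in a tube, these paths have mass at least $\exp(-Cmt^{3/2})$.

On $\mathcal A_m$, the last term in $\gamma_j$ is at least $X_{m+1}(s)-X_{m+1}(0)-1$. By convexity of $V^+$, the potential along the paths is then at most
\[
C\big(V^+(x)+V^+(x')+m+dp_m\big)\le Cmt^{0.01}.
\]
This proves the bound on $[0,\tau]$. The other end is the same after reversing time, since $h-X_{m+1}(L)\in[d,3d]$. All errors are at most $Cmt^{1.65}=CLmt^{-0.1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:kpz}]
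By (d), $\sum_{j\le n}\bar r_j$ differs from $X_1(0)-X_{n+1}(0)$ by at most $2d$, with probability tending to one. By (e), it suffices to show that $t^{-1}\sum_{j\le n}\bar r_j\to\mu(P)$ in probability. Fix a small $\delta>0$ and let $\chi(u)=\min(u/\delta,1)$.

Take $m=n$ and $p_j=j/t+\eta\chi(j/t)$ with $|\eta|\le\delta/2$. By Lemma \ref{L:window} and \eqref{E:ground-profile}, uniformly on $\mathcal A_n$,
\[
\frac1{Lt}\log\frac{\cZ_n(p)}{\cZ_n(p^0)}\longrightarrow-\int_0^P\big(\mu(u+\eta\chi(u))-\mu(u)\big)\,du .
\]
Since $\mu$ is concave and $\mu(0+)=0$, the function $u\mu'(u)$ is bounded near $0$. So the limit is differentiable at $\eta=0$. By \eqref{E:laplace} and Chernoff's bound,
\begin{equation}\label{E:bulk}
\frac1t\sum_{j\le n}\chi(j/t)\,\bar r_j\longrightarrow\int_0^P\chi(u)\mu'(u)\,du\qquad\text{in probability}.
\end{equation}
As $\delta\to0$, the right side tends to $\mu(P)$.

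It remains to bound the gaps with $j\le\delta t$. Let $m\le2\delta t$ be a power of two, and apply \eqref{E:laplace} with $p=p^0/2$. The potential of $H_m(p)$ is nonnegative, so $F_m(p)\ge0$. Lemma \ref{L:window} and Markov's inequality show that, with probability tending to one, for all such $m$,
\[
\sum_{j\le m}\frac jt\,\bar r_j\le Cm\big((m/t)^{2/3}+t^{-0.1}\big).
\]
Let $v_j$ be the time average of $e^{-r_j}$. Since $|\bar r_j|\le\bar r_j+2v_j$, we obtain
\[
\sum_{m/2<j\le m}|\bar r_j|\le Ct(m/t)^{2/3}+Ct^{0.9}+4\sum_{j\le m}v_j .
\]
By \eqref{E:DS}, the last sum has mean at most $m^2/t$. Summing over $m$, we find that $t^{-1}\sum_{j\le\delta t}|\bar r_j|$ is at most $C\delta^{2/3}+o(1)$ plus a nonnegative variable of mean at most $C\delta^2$. Combining this with \eqref{E:bulk} and letting $\delta\to0$ completes the proof.
\end{proof}

\end{document}
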